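\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hk}{\mathcal H_k}
\newcommand{\Ck}{\mathcal C_k}
\newcommand{\g}{\mathfrak g}
\newcommand{\D}{\mathsf D}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Span}{\operatorname{span}}

\title{Minimal Isometric Embeddings of Spherical Space Forms:\\
Strict Feasibility and Gram Spectrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider minimal isometric immersions of spherical space forms
$S^n/\Gamma$ into round spheres. DeTurck and Ziller showed in 1992 that every
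homogeneous space form has a minimal isometric embedding. The inhomogeneous
ones were left open. We prove that every spherical space form has such an
embedding, and for $n\geq3$ it has one in every large degree of the right
parity. The immersions of a fixed degree form a spectrahedron of Gram matrices.
We show that it contains a positive definite point by excluding all dual
certificates. We also obtain the asymptotic dimension of the moduli space and a
bound on the least target dimension.
\end{abstract}

\section{Introduction}

A long-standing problem in submanifold geometry is to decide which manifolds of
constant curvature occur as minimal submanifolds of round spheres. Takahashi
\cite{Tak} proved that an isometric immersion $F$ of an $n$-manifold into
Euclidean space is a minimal immersion into the unit sphere exactly when
$\Delta F=-nF$. For a round source, the components of $F$ are therefore
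spherical harmonics of one degree. Calabi \cite{Cal} showed that on $S^2$ the
degree determines the immersion. Do Carmo and Wallach \cite{DW} parametrized the
immersions of $S^n$ by a convex body of positive semidefinite matrices, which is
large when $n\geq3$ and the degree is at least four. The book \cite{Toth}
describes the later theory.

Much less is known for quotients. Let $\Gamma\subset O(n+1)$ be a finite group
acting freely on $S^n$. DeTurck and Ziller \cite{DZ} proved that every
\emph{homogeneous} space form $S^n/\Gamma$ has a minimal isometric embedding
into a sphere, and they expected the same of most or all of the others. Their
embeddings are orbits of a transitive group; see also \cite{EW}. This method does
not reach inhomogeneous space forms, which are the great majority. Escher
\cite{Esc} found obstructions for these. For example, the lens spaces $L(5,2)$
and $L(8,3)$ have no minimal isometric immersion of degree less than $28$ and
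$20$, respectively. We know of no earlier general existence theorem in the
inhomogeneous case.

Let $\Hk$ be the space of complex spherical harmonics of degree $k$ on
$(S^n,g)$. Put
\[
d_k=\dim\Hk,\qquad \lambda_k=k(k+n-1),\qquad m_k=\dim\Hk^\Gamma .
\]
A \emph{minimal isometric immersion of degree $k$} of $S^n/\Gamma$ is a map
$F\colon S^n\to S^N$ whose components are real elements of $\Hk^\Gamma$ and
whose induced metric is $(\lambda_k/n)g$. It has \emph{full rank} if its
components span $\Hk^\Gamma$. Call $k$ \emph{admissible} if $-I\notin\Gamma$ or
$k$ is even. The first theorem answers the question of DeTurck and Ziller.

\begin{theorem}\label{thm:main}
Let $n\geq3$, and let $\Gamma\subset O(n+1)$ be a finite group acting freely on
$S^n$. There is $k_0$ with the following properties.
\begin{enumerate}
\item For every admissible $k\geq k_0$, the space form $S^n/\Gamma$ has a
full-rank minimal isometric immersion of degree $k$.
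\item Suppose $k\geq k_0$ is even if $-I\in\Gamma$ and odd if $-I\notin\Gamma$.
Then every such immersion is an embedding of $S^n/\Gamma$.
\end{enumerate}
\end{theorem}

The parity condition in (2) is necessary. The case $n=2$ is classical. Thus
every closed manifold of constant positive curvature is, after scaling,
isometric to an embedded minimal submanifold of a sphere.

Existence in full rank also gives the size of the space of all immersions. We
identify two immersions if they differ by adding zero components and applying an
orthogonal transformation of the target. Write
$\bar\Gamma=\Gamma/(\Gamma\cap\{\pm I\})$.

\begin{theorem}[Moduli and target dimension]\label{thm:moduli}
Under the same hypotheses, let $k\to\infty$ through admissible degrees. Then
$m_k\sim d_k/|\bar\Gamma|$, and the minimal isometric immersions of degree $k$
form a compact convex set of dimension
\[
\tfrac12m_k(m_k+1)-O(k^n).
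\]
One of them has target $S^N$ with $N=O(k^{n/2})$.
\end{theorem}

Since $d_k$ has order $k^{n-1}$, the first term in the dimension dominates.

\begin{remark}
Our proof gives no numerical value for $k_0$, and we do not determine the least
possible target dimension.
\end{remark}

We follow the plan used for rational sphere maps by Danielsen-Jensen,
Grundmeier, Al Helal, Kunz, Lebl, Xiao, and Zhu \cite{DGH}. They fix a
denominator and encode the numerators by a spectrahedron of Gram matrices. After
a symmetrization they prove strict feasibility, and from this they obtain
full-rank maps, target dimensions, and moduli. Here the fixed datum is $\Gamma$.
For minimal immersions, the Gram parametrization itself is due to do Carmo and
Wallach \cite{DW}.

In \cite{DGH}, strict feasibility reduces to two $2\times2$ blocks. Our matrices
grow with $k$, so we symmetrize and exclude the dual certificates instead. The
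geometric reason for their absence is that, for $n\geq3$, most great circles are
disjoint from their $\Gamma$-translates. We construct a density on such circles
that looks isotropic from every point. It gives an approximate Gram matrix with
very small error. The main difficulty is that the linear constraints can be
degenerate near circles preserved by elements of $\Gamma$. We isolate this
degeneracy exactly, using Casimir operators of centralizers. The analytic tools
are Toeplitz operators \cite{BMS} and defect measures \cite{Ger}, including the
idea of a second microlocalization \cite{FK}. The operators $\Omega_\beta$ below
are a form of John's equations for the X-ray transform \cite{John}.

Section~\ref{sec:gram} states the Gram criterion. Section~\ref{sec:circles}
studies great circles that meet their translates, and Section~\ref{sec:limit}
shows that the constraints cannot concentrate on them.
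Section~\ref{sec:density} constructs the density. Strict feasibility is proved
in Section~\ref{sec:feasible}, and the two theorems are deduced in
Section~\ref{sec:moduli}.

\section{The Gram-matrix criterion}\label{sec:gram}

Invariant measures are normalized to have mass one. On $\End\Hk$ we use the
Hilbert--Schmidt inner product and write $\|\cdot\|$ for its norm. The degree $k$
is always admissible, so $\bar\Gamma$ acts on $\Hk$. Let $\Pi$ be the orthogonal
projection onto $\Hk^\Gamma$.

Define a linear map $\tau$ from $\End\Hk$ to complex symmetric $2$-tensors on
$S^n$ by letting $\tau(fh^*)$ be the symmetric part of $df\otimes d\bar h$. It is
equivariant, and $\tau(I)=d_k(\lambda_k/n)g$. The \emph{Gram spectrahedron} is
\[
\mathcal S_k=\{H\in\End\Hk:\ H\text{ real},\ H=\Pi H\Pi\geq0,\
\tau(H)=\tau(I)\}.
\]
Assign to $F=(f_0,\dots,f_N)$ the Gram matrix $H=d_k\sum f_if_i^*$. By
Takahashi's theorem, $F$ is a minimal isometric immersion of degree $k$ exactly
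when $H\in\mathcal S_k$. The matrix $H$ determines $F$ up to the equivalence
above, and the least target is $S^{\operatorname{rank}H-1}$. Full rank means that
$H$ is positive definite on $\Hk^\Gamma$.

Put $\Gamma^\circ=\Gamma\setminus\{\pm I\}$. An element $\gamma\in\Gamma^\circ$
has no real eigenvalue. Indeed, $1$ is excluded by freeness, and $-1$ would force
$\gamma^2=I$ and then $\gamma=-I$. If $\Gamma^\circ$ is empty, then
$I\in\mathcal S_k$. Until Section~\ref{sec:moduli} we therefore assume that
$\Gamma^\circ$ is nonempty. Then $n$ is odd and $\Gamma\subset G=SO(n+1)$.

An irreducible representation of $G$ has \emph{low spin} if it occurs in the
symmetric $2$-tensors on $S^n$. This class contains the trivial representation
and is closed under complex conjugation. In any unitary representation, $P$
denotes the projection onto the sum of the low-spin isotypic components. Let $G$
act on $\End\Hk$ by conjugation, and set
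\[
\Ck=P(\End\Hk).
\]
Then $P$ preserves Hermitian operators, and $\tau=\tau P$.

\begin{proposition}[Gram criterion]\label{prop:gram}
Suppose that the following holds for each Hermitian $Q\in\Ck$ commuting with
$\Gamma$: if $\Pi Q\geq0$, then $\tr Q\geq0$, with equality only if $\Pi Q=0$.
Then $\mathcal S_k$ contains a matrix that is positive definite on $\Hk^\Gamma$.
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the image under $P$ of the Hermitian operators on
$\Hk^\Gamma$. The image $\mathcal O$ of the positive definite ones is an open
convex cone in $\mathcal V$. Suppose $I\notin\mathcal O$.

If $I\notin\mathcal V$, there is a Hermitian $Q\in\Ck$ orthogonal to $\mathcal V$
with $\tr Q<0$. In this case $\Pi Q\Pi=0$. If $I\in\mathcal V$, separation gives
a Hermitian $Q\in\Ck$ with $0\neq\Pi Q\Pi\geq0$ and $\tr Q\leq0$. Averaging $Q$
over conjugation by $\Gamma$ changes neither $\Pi Q\Pi$ nor $\tr Q$. Both cases
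thus contradict the hypothesis.

Hence $PH=I$ for some $H>0$ on $\Hk^\Gamma$, and so $\tau(H)=\tau(I)$. The real
part of $H$ is the required matrix.
\end{proof}

We need one quantitative property of low spin. Identify the Lie algebra $\g$ with
$\bigwedge^2\R^{n+1}$. In a unitary representation, let $L_\xi$ be the
self-adjoint generator associated with $\xi\in\g$, and regard $L$ as a
$\g$-valued operator. For $\beta\in\bigwedge^4\R^{n+1}$, put
\[
\D=(1+L\cdot L)^{1/2},\qquad \Omega_\beta=\beta\cdot(L\wedge L),\qquad
Z=\sum_\beta\Omega_\beta^2,
\]
where the sum is over an orthonormal basis. These operators are symmetric, and
$\D$ and $Z$ are scalar on each isotypic component.

\begin{lemma}\label{lem:spin}
For each $j$ there is $C_j$ such that
$\|\Omega_\beta f\|\leq C_j|\beta|\,\|\D f\|$ in every irreducible constituent of
$\g^{\otimes i}\otimes U$, where $i\leq j$ and $U$ has low spin. In particular,
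$0\leq Z\leq C\D^2$ on the range of $P$.
\end{lemma}

\begin{proof}
All these representations occur in the sections of one homogeneous vector bundle
over $S^n$. On those sections, $L$ is a first-order operator with scalar
principal symbol $\pm x\wedge p$ at the covector $(x,p)$. Hence $L\wedge L$ has
order at most one, while $\|\D f\|$ is equivalent to the $H^1$ norm.
\end{proof}

\section{Great circles that meet their translates}\label{sec:circles}

The obstacle to feasibility is the set of great circles that meet one of their
translates. In this section we show that this set is thin in two ways.

Let $X\subset\g$ be the manifold of unit decomposable bivectors. Its points are
the oriented $2$-planes, or equivalently the oriented great circles. Two circles
$c,c'$ meet exactly when $c\wedge c'=0$. Put
\[
B_\gamma=\{c\in X:c\wedge\gamma c=0\},\qquad
B=\bigcup_{\gamma\in\Gamma^\circ}B_\gamma .
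\]
The set $B$ is compact and $\Gamma$-invariant. We never have $\gamma c=-c$ for
$\gamma\in\Gamma$, since such a $\gamma$ would have the eigenvalues $1$ and $-1$.

\begin{lemma}\label{lem:cones}
Let $\gamma\in\Gamma^\circ$, let $x,\omega$ be orthonormal, and let
$0\leq\alpha<\pi/2$. For unit vectors $w\perp x,\omega$, put
\[
c_\pm(w)=x\wedge(\cos\alpha\,w\pm\sin\alpha\,\omega).
\]
Then neither $\gamma c_+(w)\wedge c_+(w)$ nor $\gamma c_+(w)\wedge c_-(w)$
vanishes for all $w$.
\end{lemma}

\begin{proof}
Suppose first that $n\geq5$. Let $r$ be the reflection in $\omega^\perp$, so that
$c_-=rc_+$, and let $\rho$ be $\gamma$ or $r\gamma$. No real eigenvector of
$\rho$ lies in $\omega^\perp$. Thus $x$ is not an eigenvector, and the real
eigenspaces have dimension at most one.

If a plane $c\ni x$ meets $\rho c$, there is $y\neq0$ with $y,\rho y\in c$.
Finitely many planes arise from eigenvectors $y$. Otherwise
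$c=\Span(y,\rho y)$, and after scaling $y$ we have $x=(a\rho+b)y$ with
$a^2+b^2=1$. This equation determines $y$, except for finitely many $(a,b)$, for
which $y$ is confined to a line. These planes therefore form a set of dimension
at most one. The planes $c_+(w)$ form a set of dimension $n-2>1$, which proves
the lemma in this case.

Now let $n=3$. Identify $\R^4$ with the quaternions so that $x=1$, and write
$\gamma y=q_1y\bar q_2$. On the self-dual and anti-self-dual parts of $\g$, the
map $\gamma$ acts by rotations $R_1,R_2$ of $\R^3$. Up to a nonzero constant,
\[
\gamma(1\wedge v)\wedge(1\wedge v')=v'\cdot(R_1-R_2)v .
\]
Let $R_i$ have unit axis $e_i$ and angle $\theta_i$, and put
$a_i=1-\cos\theta_i$. Since $\gamma$ has no real eigenvalue, $a_1\neq a_2$. We
may assume $a_1>a_2$. The symmetric part of $R_1-R_2$ is
\[
S=E-(a_1-a_2)I,\qquad E=a_1e_1e_1^t-a_2e_2e_2^t .
\]
If $\alpha=0$, choose $w\perp\omega,e_1$. Then $w\cdot Sw<0$, which proves both
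assertions. Assume from now on that $\alpha>0$.

Suppose the first expression vanishes identically. Its odd and even parts in $w$
show that $\omega$ is an eigenvector of $S$ and that $S$ is scalar on
$\omega^\perp$. So $E$ has a repeated eigenvalue. If $E$ had rank two, its
eigenvalues would be positive, zero, and negative. Hence $E=(a_1-a_2)ee^t$ for a
unit vector $e$. But then $v\cdot Sv$ vanishes at only two unit vectors, a
contradiction.

Suppose the second expression vanishes identically. Let $\bar e_i$ be the
projection of $e_i$ to $\omega^\perp$. The odd part gives
$\sin\theta_1\,\bar e_1=\sin\theta_2\,\bar e_2$. The even part shows that
$a_1\bar e_1\bar e_1^t-a_2\bar e_2\bar e_2^t$ is scalar on the plane
$\omega^\perp$. Both terms are semidefinite of rank at most one, so the scalar is
zero. Thus $a_1|\bar e_1|^2=a_2|\bar e_2|^2=:m$. Since
$\sin^2\theta_i=a_i(2-a_i)$, we get $(2-a_1)m=(2-a_2)m$, and so $m=0$. It follows
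that $\omega\cdot S\omega=0$ and $w\cdot Sw=a_2-a_1$. The even part is then
$(a_2-a_1)\cos^2\alpha\neq0$, again a contradiction.
\end{proof}

In particular, $B$ is a proper real algebraic subset of $X$ and has measure zero.

A covector at $c$ is an element of $c\otimes c^\perp$ and has rank at most two.
On functions on $X$, the principal symbol of $L$ at a covector $p$ is a bivector
obtained from $p$ by a quarter turn in $c$. Hence the principal symbol of the
fourth-order operator $Z$ is nonzero exactly at covectors of rank two. Let
$X^\gamma$ denote the fixed set of $\gamma$ in $X$.

\begin{lemma}\label{lem:hypersurface}
Let $\gamma\in\Gamma^\circ$.
\begin{enumerate}
\item If $c\in X^\gamma$, there is $\varphi\in C^\infty(X,\R)$ vanishing on
$X^\gamma$ such that $d\varphi(c)$ has rank two.
\item If $c\in B_\gamma\setminus X^\gamma$, there is
$\varphi\in C^\infty(X,\R)$ vanishing on $B_\gamma$ such that $d\varphi(c)$ has
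rank two.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\gamma$ rotate $c$ by $\theta$ and an invariant plane $c_1\perp c$ by
$\theta_1$. The subspace $c\otimes c_1$ of $T_cX$ splits into the complex linear
and the antilinear maps $c\to c_1$. Nonzero maps of either kind have rank two. On
these summands $\gamma$ acts by rotations through $\theta_1\mp\theta$. They are
not both trivial, because $\theta\notin\pi\mathbb Z$. Take $\xi\neq0$ in a
summand with nontrivial action, and put $\varphi(c')=\xi\cdot(\gamma c'-c')$.

(2) Here $c=\Span(y_0,y_1)$, where $y_j=\gamma^jy_0$ and $y_0,y_1,y_2$ are
independent. Choose $z\neq0$ orthogonal to these three vectors, and put
\[
\varphi(c')=(y_0\wedge y_1\wedge y_2\wedge z)\cdot(c'\wedge\gamma c').
\]
If $y_0$ and $y_1$ move with velocities $a$ and $b$, the derivative of $\varphi$
is a nonzero constant times $z\cdot b-\gamma^{-1}z\cdot a$. This covector has
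rank two, since $z$ and $\gamma^{-1}z$ are independent.
\end{proof}

\section{Limit measures of the constraints}\label{sec:limit}

We next relate operators on $\Hk$ to pairs of great circles. For $c=x\wedge v$
with $x,v$ orthonormal, let $\phi_c\in\Hk$ be the unit vector proportional to
$y\mapsto(y\cdot(x+iv))^k$. It is defined up to a phase. Write $M_\xi$ for the
generators on $\Hk$, with the sign for which
$\langle M_\xi\phi_c,\phi_c\rangle=k\,\xi\cdot c$. Put
\[
T_f=d_k\int_Xf(c)\,\phi_c\phi_c^*\,dc .
\]
By the Borel--Weil theorem these are the Toeplitz operators of the complex
quadric $X$. We use the following standard facts \cite{BMS}. The map
$f\mapsto T_f$ is positive, equivariant, and onto $\End\Hk$. Also $T_1=I$ and
$\tr T_f=d_k\int f$. For continuous $f,h$, as $k\to\infty$,
\[
\|T_fT_h-T_{fh}\|_{\mathrm{op}}\to0,\qquad
\|k^{-1}M_\xi-T_{\xi\cdot c}\|_{\mathrm{op}}\to0 .
\]

On $\End\Hk$, put $A_\xi Q=M_\xi Q$ and $A'_\xi Q=QM_\xi$, so that $L=A-A'$. A
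\emph{polynomial operator} is a fixed polynomial in the components of $A/k$ and
$A'/k$. Its \emph{symbol} is obtained by substituting $(c,c')\in X\times X$.

Every bounded sequence $Q_k\in\End\Hk$ with $k\to\infty$ has a subsequence with a
\emph{limit measure} $\nu\geq0$ on $X\times X$, defined by
\[
\langle T_fQ_kT_h,Q_k\rangle\longrightarrow\int f(c)h(c')\,d\nu .
\]
We pass to subsequences without comment. The facts above and the Cauchy--Schwarz
inequality give the following properties.
\begin{enumerate}
\item[(M1)] If $Z_k$ is a Hermitian polynomial operator with symbol $z$, then
$\langle\theta(Z_k)Q_k,Q_k\rangle\to\int\theta(z)\,d\nu$ for continuous $\theta$.
\item[(M2)] The limit measure of $\gamma Q_k$ is $(\gamma\times1)_*\nu$.
\item[(M3)] If $Q_k'$ has limit measure $\nu'$, then a limit measure of
$Q_k+Q_k'$ is at most $2\nu+2\nu'$. For unit vectors and any Borel set $S$,
\[
\limsup|\langle Q_k,Q_k'\rangle|\leq\nu(S)^{1/2}+\nu'(S^c)^{1/2}.
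\]
\end{enumerate}
By a diagonal argument, the set $\mathfrak M$ of limit measures of unit vectors
$Q_k\in\Ck$ is weak-$*$ compact. If $f$ is smooth, then $d_k^{-1/2}T_f$ has as
its limit measure $|f|^2dc$, placed on the diagonal.

\begin{lemma}\label{lem:decay}
Let $Z_k$ be a Hermitian polynomial operator with symbol $z$, and let $\eta>0$.
The projection of $\phi_c\phi_{c'}^*$ onto the spectral subspace of $Z_k$ for
$\{t:|t-z(c,c')|\geq\eta\}$ has norm $O(k^{-j})$ for every $j$, uniformly in
$c,c'$.
\end{lemma}

\begin{proof}
Realize $\Hk$ in the $k$th tensor power of $\mathbb C^{n+1}$. Then $\phi_c$ is a
product vector, and $M_\xi-k\,\xi\cdot c$ is a sum of $k$ operators of mean zero,
each acting in one slot. Apply a product of $j$ such sums to $\phi_c$ and expand
the squared norm. A term vanishes if some slot is used exactly once, so the
squared norm is $O(k^j)$. Expanding $Z_k$ about $(c,c')$ now gives
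$\|(Z_k-z(c,c'))^j(\phi_c\phi_{c'}^*)\|=O(k^{-j/2})$ for all $j$. The spectraltheorem finishes the proof.
\end{proof}

Put
\[
\mathcal I=\{(c,c'):c\wedge c'=0\},\qquad F_1=\{(c,-c):c\in X\}.
\]
The next result says that, away from $F_1$, the constraints do not concentrate on
the sets studied in Section~\ref{sec:circles}.

\begin{proposition}[Nonconcentration]\label{prop:noncon}
Let $\nu$ be a limit measure of a bounded sequence $Q_k\in\Ck$. Then $\nu$ is
supported on $\mathcal I$, and for every $\gamma\in\Gamma^\circ$,
\[
\nu\bigl((B\times X)\setminus F_1\bigr)=0,\qquad
\nu\bigl(\{\gamma c\wedge c'=0\}\setminus F_1\bigr)=0 .
\]
\end{proposition}

\begin{proof}
We may assume $\|Q_k\|\leq1$. Choose $r_k\to\infty$ so slowly that, along a
subsequence,
\[
\lim_{r\to\infty}\limsup_k\|1_{(r,r_k]}(\D)Q_k\|=0 .
\]
By (M3), it suffices to treat sequences with spectrum in $\D\leq r$ for a fixed
$r$, and sequences with spectrum in $\D>r_k$.

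In the first case $Q_k=d_k^{-1/2}T_{f_k}$, where $f_k$ lies in a fixed
finite-dimensional space of smooth functions. On that space $d_k^{-1/2}T$ is
asymptotically isometric. Hence $\nu$ is a measure $|f|^2dc$ on the diagonal, and
the assertions hold because $B$ has measure zero.

In the second case, consider the uniformly bounded Hermitian operators
\[
\hat c=A/k,\qquad \hat u=L\D^{-1},\qquad \hat s=\D/k .
\]
The components of $\hat c$ transform in the adjoint representation. They
therefore shift highest weights by a root or by zero, and such a shift changes
$\D$ by a bounded amount. So $[\D,\hat c]$ is bounded, and any fixed word in our
operators sends $Q_k$ into the spectral range $\D>r_k-O(1)$. On that range the
operators commute up to $O(1/r_k)+O(1/k)$. By the spectral theorem, there is a
compactly supported measure $\tilde\nu\geq0$ such that
\[
\langle\hat pQ_k,Q_k\rangle\longrightarrow\int p\,d\tilde\nu
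\]
for every polynomial $p(c,u,s)$. Here $\hat p=p(\hat c,\hat u,\hat s)$ in any
ordering. The measure $\nu$ is the image of $\tilde\nu$ under
$(c,u,s)\mapsto(c,c-su)$.

We first locate the support. On $\Hk$ we have $M\wedge M=0$ and
$M\cdot M=\lambda_k$. The same identities hold for $A$ and for $A'=A-L$, whence
\[
A\wedge L+L\wedge A=L\wedge L,\qquad A\cdot L+L\cdot A=L\cdot L .
\]
Divide by $k\D$ and use Lemma~\ref{lem:spin}. On the support of $\tilde\nu$ we
obtain
\[
c,u\in X,\qquad c\wedge u=0,\qquad 2\,c\cdot u=s\geq0 .
\]
Thus $c=x\wedge v$ and $u=x\wedge\omega$ for unit vectors $v,\omega\perp x$, with
$v\cdot\omega=s/2=:\sin\alpha$. In the notation of Lemma~\ref{lem:cones},
\begin{equation}\label{eq:leaf}
(c,c')=(c_+(w),c_-(w))\quad\text{for some }w .
\end{equation}
Hence $\nu$ is supported on $\mathcal I$, and $(c,c')\in F_1$ exactly when $s=2$.

Next we show that $\tilde\nu$ is spread out in $w$. Put
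$K_\beta=\Omega_\beta\D^{-1}$. By Lemma~\ref{lem:spin}, this Hermitian operator
is bounded on the vectors obtained from $\Ck$ by words of bounded length. It
commutes with $\hat s$. On such vectors in the range $\D>r_k-O(1)$, we have
\begin{align*}
[K_\beta,\hat u]&=[\Omega_\beta,L]\D^{-2}=O(1/r_k),\\
[K_\beta,\hat c]&=[\Omega_\beta,\hat c]\D^{-1}+K_\beta[\hat c,\D]\D^{-1}
=[\Omega_\beta,\hat c]\D^{-1}+O(1/r_k).
\end{align*}
The first line uses that the components of $[\Omega_\beta,L]$ are multiples of
operators $\Omega_{\beta'}$. Define $\eta_\beta(u)\in\g$ by
$\eta_\beta(u)\cdot\xi=2\beta\cdot(u\wedge\xi)$. Let $Y_\beta$ be the polynomial
vector field that fixes $u,s$ and rotates $c$ by $\eta_\beta(u)$. The Leibniz
rule gives
\[
i[K_\beta,\hat p]Q_k=\pm\widehat{Y_\beta p}\,Q_k+o(1).
\]
Pairing with $Q_k$ and using $\|K_\beta Q_k\|\leq C$, we find
\begin{equation}\label{eq:transport}
\Bigl|\int Y_\beta p\,d\tilde\nu\Bigr|\leq
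C\Bigl(\int p^2\,d\tilde\nu\Bigr)^{1/2}
\end{equation}
for real polynomials $p$. By approximation this holds for real $C^1$ functions.

Let $q$ be a real polynomial. Apply \eqref{eq:transport} to
$p=\epsilon\arctan(q/\epsilon)\,Y_\beta q$ and let $\epsilon\to0$. This gives
$\int_{\{q=0\}}(Y_\beta q)^2\,d\tilde\nu=0$. By iteration, all derivatives
$Y_{\beta_1}\cdots Y_{\beta_j}q$ vanish at $\tilde\nu$-almost every zero of $q$.

For $u\in X$, the elements $\eta_\beta(u)$ span the Lie algebra of $SO(u^\perp)$.
By analyticity, at almost every zero of $q$ the polynomial therefore vanishes on
the whole $SO(u^\perp)$-orbit. This orbit is obtained by letting $w$ vary in
\eqref{eq:leaf}. For $q=|\gamma c\wedge c|^2$ and $q=|\gamma c\wedge c'|^2$,
Lemma~\ref{lem:cones} shows that this is possible only when $s=2$.
\end{proof}

\section{An isotropic density away from the bad set}\label{sec:density}

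The identity operator is $T_1$. We now replace the constant function $1$ by a
density that avoids $B$ and has the same low-spin part.

\begin{proposition}\label{prop:density}
For every neighborhood $U$ of $B$ there is a smooth function $\mu\geq0$ on $X$
that vanishes near $B$, is positive outside $U$, and satisfies $P\mu=1$.
\end{proposition}

\begin{proof}
There is a neighborhood $U_0\subset U$ of $B$ such that
\begin{equation}\label{eq:half}
\int_{U_0}|f|^2\leq\tfrac12\int_X|f|^2\qquad\text{for all }f\in PL^2(X).
\end{equation}
Otherwise there would be smooth unit vectors $f_j\in PL^2(X)$ with at least half
their mass within distance $1/j$ of $B$. The measures $|f_j|^2dc$, placed on the
diagonal, belong to $\mathfrak M$. A weak-$*$ limit would give positive mass to
$(B\times X)\setminus F_1$, contrary to Proposition~\ref{prop:noncon}.

Choose a smooth $\psi$ with $0\leq\psi\leq1$ that vanishes near $B$ and equals
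$1$ outside $U_0$. By \eqref{eq:half}, $P\psi P\geq\frac12$ on $PL^2(X)$. Set
\[
\mathcal Rf=\psi\,(P\psi P)^{-1}Pf .
\]
Then $P\mathcal Rf=Pf$, and $\mathcal R$ preserves real functions. Since $P$
commutes with $G$, all iterated commutators of $P\psi P$ with the $L_\xi$ are
bounded. The same is then true of its inverse, so $\mathcal R$ is bounded on
every Sobolev space $H^m(X)$.

Call a smooth function $\mu\geq0$ \emph{acceptable} if $P\mu=1$ and $\mu>0$ on
$\supp\psi$. The constant $1$ is acceptable. We enlarge the zero set in finitely
many steps.

\medskip\noindent\textbf{Claim.}
Let $\mu$ be acceptable. Let $0\leq\chi\leq1$ be smooth with support disjoint
from $\supp\psi$, and let $\varphi$ be a smooth real function with $d\varphi$ of
rank two on $\supp\chi$. Then some acceptable $\mu'$ vanishes wherever $\mu$
does, and also near each zero of $\varphi$ in the interior of $\{\chi=1\}$.

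\medskip\noindent\emph{Proof of the claim.}
Put $a=\chi\mu$. The principal symbol of $Z$ is nonzero at $d\varphi$ on
$\supp\chi$. Dividing repeatedly by this symbol, we find for any $j,l$ and large
$|t|$ amplitudes $a_t,b_t$, bounded in $C^\infty$, such that
\[
e^{it\varphi}a=t^{-4j}Z^j(e^{it\varphi}a_t)+t^{-l}e^{it\varphi}b_t .
\]
Lemma~\ref{lem:spin} gives $\|PZ^jf\|_{H^m}\leq C\|f\|_{H^{m+2j}}$. Hence
\[
\|P(e^{it\varphi}a)\|_{H^m}=O(|t|^{m-2j}+|t|^{m-l}),
\]
which is integrable in $t$ when $j$ and $l$ are large.

Take $\theta\in C_c^\infty(\R)$ with $0\leq\theta\leq1$ and $\theta=1$ near $0$.
Put $e_\epsilon=\theta(\varphi/\epsilon)a$. By Fourier inversion,
\[
Pe_\epsilon=\frac{\epsilon}{2\pi}\int\hat\theta(\epsilon t)\,
P(e^{it\varphi}a)\,dt=O(\epsilon)\quad\text{in every }H^m .
\]
So $\mathcal Re_\epsilon=\mathcal RPe_\epsilon$ tends uniformly to zero. It is
supported in $\supp\psi$, where $e_\epsilon=0$ and $\mu$ has a positive lower
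bound. For small $\epsilon$, the function
$\mu'=\mu-e_\epsilon+\mathcal Re_\epsilon$ has the stated properties. \qed

\medskip
Fix $\gamma\in\Gamma^\circ$. By compactness and
Lemma~\ref{lem:hypersurface}(1), finitely many applications of the claim make
$\mu$ vanish on an open set $O\supset X^\gamma$. Lemma~\ref{lem:hypersurface}(2)
then treats the compact set $B_\gamma\setminus O$ in the same way. Repeating this
for every $\gamma$ proves the proposition.
\end{proof}

\section{Strict feasibility}\label{sec:feasible}

If $Q$ is as in Proposition~\ref{prop:gram}, then
$\Pi Q=|\bar\Gamma|^{-1}\sum_{\gamma\in\bar\Gamma}\gamma Q$. The spaces
$\gamma\Ck$ need not be independent, so $\Pi Q$ may be far smaller than $Q$. We
first remove this cancellation.

For a nonempty subset $\sigma\subset\bar\Gamma$, put
\[
F_\sigma=\{(c,c'):c=-\gamma c'\text{ for all }\gamma\in\sigma\}.
\]
This set misses the diagonal. We use only left cosets $\sigma=\gamma\Lambda$ of
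subgroups $\Lambda\subset\bar\Gamma$, including singletons, which we denote by
$\gamma$. Let $\sigma\vee\sigma'$ be the smallest coset containing $\sigma$ and
$\sigma'$. Then
\begin{equation}\label{eq:join}
F_\sigma\cap F_{\sigma'}=F_{\sigma\vee\sigma'},\qquad
F_\sigma\subset B\times X\quad\text{if }|\sigma|>1 .
\end{equation}

Let $\sigma=\gamma\Lambda$ with $|\Lambda|>1$. Let $\g^\Lambda$ be the subalgebra
fixed by $\Lambda$, and let $p_\Lambda$ be the orthogonal projection onto it. The
Casimir operator $C_\Lambda=|p_\Lambda L|^2$ on $\End\Hk$ commutes with left
multiplication by $\Lambda$. The symbol of $k^{-2}C_\Lambda$ is
$|p_\Lambda(c-c')|^2$. The function
\[
h_\sigma(c,c')=4-|p_\Lambda(\gamma^{-1}c-c')|^2
\]
is nonnegative and has zero set $F_\sigma$.

Given numbers $0<\delta_2\leq\delta_3\leq\dots<1$, write
$\delta_\sigma=\delta_{|\sigma|}$ and define
\[
W_\sigma=\gamma\cdot\operatorname{Range}
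1_{[4-\delta_\sigma,\infty)}(k^{-2}C_\Lambda),\qquad
N_\sigma=\{h_\sigma\leq\delta_\sigma\}.
\]
These do not depend on the choice of $\gamma\in\sigma$. By (M1) and (M2), limit
measures of $W_\sigma$ are supported in $N_\sigma$, and those of $W_\sigma^\perp$
are supported in $\{h_\sigma\geq\delta_\sigma\}$. For singletons put
$W_\gamma=\gamma\Ck$. Finally, set
\[
W'_\sigma=W_\sigma\cap\bigcap_{\sigma'\supsetneq\sigma}W_{\sigma'}^\perp .
\]

\begin{lemma}[Stable decomposition]\label{lem:decomp}
The $\delta_m$ can be chosen so that every $N_\sigma$ misses the diagonal and the
following holds for large $k$. For each $Q\in\Ck$, the operator $R=\Pi Q$ has a
decomposition
\[
R=\sum_\sigma R_\sigma,\qquad R_\sigma\in W'_\sigma,\qquad
\sum_\sigma\|R_\sigma\|^2\leq2\|R\|^2,\qquad
\tr R_1=\frac{\tr Q}{|\bar\Gamma|}.
\]
\end{lemma}

\begin{proof}
If $\sigma\subset\sigma'$, the projections onto $W_\sigma$ and $W_{\sigma'}$
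commute. To see this, translate so that both cosets are subgroups
$\Lambda\subset\Lambda'$. Then $C_\Lambda$ commutes with
$\g^\Lambda\supset\g^{\Lambda'}$, while $P$ commutes with all of $\g$. It follows
that
\[
W_\sigma=W'_\sigma\oplus
\Bigl(W_\sigma\cap\sum_{\sigma'\supsetneq\sigma}W_{\sigma'}\Bigr).
\]
Apply this to each $\gamma Q$, and then repeatedly to the remainders. We get
$R=\sum R_\sigma$ with $R_\sigma\in W'_\sigma$. The difference
$|\bar\Gamma|^{-1}Q-R_1$ lies in the sum of the $W_\Lambda$ with $|\Lambda|>1$.
Since $C_\Lambda I=0$, this difference has trace zero.

It remains to prove the norm bound. Let $J$ be the number of cosets, and put
$\epsilon=1/(4J)$. It suffices to show that, for $\sigma\neq\sigma'$ and unit
vectors $Q_k\in W'_\sigma$ and $Q'_k\in W'_{\sigma'}$,
\begin{equation}\label{eq:angle}
\limsup|\langle Q_k,Q_k'\rangle|\leq\epsilon .
\end{equation}
If one coset contains the other, the two spaces are orthogonal. Otherwise
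$\sigma''=\sigma\vee\sigma'$ is strictly larger than both. The limit measures
$\nu,\nu'$ of the two sequences then vanish on the open neighborhood
\[
O=\{h_{\sigma''}<\delta_{\sigma''}\}
\]
of $F_{\sigma''}$. We choose the $\delta_m$ in decreasing order of $m$, always so
small that the $N_\sigma$ miss the diagonal. Thus $O$ is already fixed when
$\delta_\sigma$ and $\delta_{\sigma'}$ are chosen. There are three cases.

Suppose $|\sigma|,|\sigma'|>1$. By \eqref{eq:join} and compactness, we can
arrange that $N_\sigma\cap N_{\sigma'}\subset O$. Then $\nu$ and $\nu'$ are
mutually singular, and (M3) gives \eqref{eq:angle}.

Suppose $\sigma=\{\gamma\}$ and $|\sigma'|>1$. The measures in
$(\gamma\times1)_*\mathfrak M$ that vanish on $O$ form a compact set. By
Proposition~\ref{prop:noncon}, each of them vanishes on
$(B\times X)\setminus F_\gamma$. By \eqref{eq:join}, each therefore vanishes on
$F_{\sigma'}$. Compactness shows that for small $\delta_{\sigma'}$ all of them
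give mass at most $\epsilon^2$ to $N_{\sigma'}$. Now use (M3) with
$S=N_{\sigma'}$.

Suppose $\sigma=\{\gamma\}$ and $\sigma'=\{\gamma'\}$. Put
$\mathcal I_\gamma=(\gamma\times1)\mathcal I$. By
Proposition~\ref{prop:noncon}, $\nu$ is supported on $\mathcal I_\gamma$ and
vanishes on $\mathcal I_{\gamma'}\setminus F_\gamma$. The corresponding
statements hold for $\nu'$. So $\min(\nu,\nu')$ is carried by
$F_\gamma\cap F_{\gamma'}\subset O$ and is zero. Again (M3) gives
\eqref{eq:angle}.
\end{proof}

We can now exclude the dual certificates. The density of
Section~\ref{sec:density} forces a certificate to concentrate over $B$.
Nonconcentration then pushes it off the diagonal, which is impossible for a
positive operator.

\begin{theorem}[Strict feasibility]\label{thm:feasible}
For every large admissible $k$, the spectrahedron $\mathcal S_k$ contains a
matrix that is positive definite on $\Hk^\Gamma$.
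\end{theorem}

\begin{proof}
We verify the hypothesis of Proposition~\ref{prop:gram}. If $\Pi Q=0$, then
Lemma~\ref{lem:decomp} gives $\tr Q=0$. So if the hypothesis fails for infinitely
many $k$, there are $Q_k\in\Ck$ such that $R=\Pi Q_k$ satisfies
\[
R\geq0,\qquad\|R\|=1,\qquad\tr Q_k\leq0 .
\]
We omit the index $k$ on $R$ and on its parts $R_\sigma$ from
Lemma~\ref{lem:decomp}. Let $\nu$ and $\nu_\sigma$ be their limit measures.

Let $\mu$ be as in Proposition~\ref{prop:density}. By equivariance, $PT_\mu=I$.
Hence $\tr(T_\mu R_1)=\tr R_1\leq0$. For $\sigma\neq\{1\}$, write
\begin{equation}\label{eq:error}
\tr(T_\mu R_\sigma)=d_k\int\mu(c)\,
\langle R_\sigma,\phi_c\phi_c^*\rangle\,dc .
\end{equation}
We claim that the integrand is $O(k^{-j})$ for every $j$, uniformly on
$\supp\mu$.

If $|\sigma|>1$, this follows from Lemma~\ref{lem:decay}, because $N_\sigma$
misses the diagonal. If $\sigma=\{\gamma\}$, the inner product has the same
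modulus as $\langle\gamma^{-1}R_\gamma,\phi_{\gamma^{-1}c}\phi_c^*\rangle$, and
$\gamma^{-1}R_\gamma\in\Ck$. On $\Ck$ we have $k^{-4}Z=O(k^{-2})$ by
Lemma~\ref{lem:spin}. The symbol of $k^{-4}Z$ at $(\gamma^{-1}c,c)$ is
$4|\gamma^{-1}c\wedge c|^2$, which is bounded away from zero on $\supp\mu$. So
Lemma~\ref{lem:decay} applies again.

Since $d_k$ grows polynomially, \eqref{eq:error} tends to zero. Thus
$\tr(T_\mu R)\leq o(1)$. As $0\leq R^2\leq R$ and $T_\mu\geq0$,
\[
\int\mu(c)\,d\nu=\lim\tr(T_\mu R^2)=0 .
\]
The neighborhood $U$ in Proposition~\ref{prop:density} is arbitrary, so $\nu$ is
supported in $B\times X$.

Let $N$ be the union of the sets $F_\gamma$ and of the sets $N_\sigma$ with
$|\sigma|>1$. It is compact and misses the diagonal. Each $\nu_\sigma$ vanishes
on $(B\times X)\setminus N$; for singletons this is
Proposition~\ref{prop:noncon}. By (M3), $\nu$ is therefore supported in $N$.

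Choose a finite partition of unity $\{f_i\}$ on $X$ such that
$\supp f_i\times\supp f_i$ misses $N$. Then $\|T_{f_i}RT_{f_i}\|\to0$. Since
$R\geq0$, the Cauchy--Schwarz inequality gives
\[
\|T_{f_i}RT_{f_j}\|^2
=\bigl\langle R^{1/2}T_{f_i}^2R^{1/2},\,R^{1/2}T_{f_j}^2R^{1/2}\bigr\rangle
\leq\|T_{f_i}RT_{f_i}\|\,\|T_{f_j}RT_{f_j}\| .
\]
Summing over $i,j$ shows that $\|R\|\to0$, a contradiction.
\end{proof}

\section{Embeddings, moduli, and target dimensions}\label{sec:moduli}

With a positive definite Gram matrix available, it remains to separate points and
count dimensions. We again allow $\Gamma^\circ$ to be empty.

Let $G_k$ be the Gegenbauer polynomial normalized by $G_k(1)=1$, so that
$d_kG_k(x\cdot y)$ is the reproducing kernel of $\Hk$. We use two classical facts
\cite{Sze}. First,
\[
|G_k(\cos t)|\leq C(k\sin t)^{-(n-1)/2}\qquad(0<t<\pi).
\]
Second, $G_k(\cos(s/k))$ converges locally uniformly to a normalized Bessel
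function whose modulus is less than one for $s>0$. The reproducing kernel of
$\Hk^\Gamma$ is
\[
K(x,y)=\frac{d_k}{|\bar\Gamma|}\sum_{\gamma\in\bar\Gamma}G_k(x\cdot\gamma y).
\]
Elements of $\Gamma^\circ$ have no real eigenvalue. Hence there is $\eta>0$ such
that, for each $x,y$, at most one class $\gamma\in\bar\Gamma$ has
$|x\cdot\gamma y|>1-\eta$. In particular,
\begin{equation}\label{eq:diag}
K(x,x)=\frac{d_k}{|\bar\Gamma|}\,(1+o(1))\quad\text{uniformly in }x .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Theorem~\ref{thm:feasible} when $\Gamma^\circ$ is nonempty, and
otherwise follows by taking $H=I$.

For (2), suppose that for infinitely many $k$ of the stated parity, a full-rank
immersion $F$ identifies points $x,y$ in different $\Gamma$-orbits. Then all
elements of $\Hk^\Gamma$ agree at $x$ and $y$, so $K(x,y)=K(x,x)$. By
\eqref{eq:diag}, some $\gamma$ satisfies $G_k(x\cdot\gamma y)=1+o(1)$. The two
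facts above show that $\gamma y$ is at distance $o(1/k)$ from $x$ or from $-x$.
If $-I\in\Gamma$, we may choose $\gamma$ so that the first alternative holds. If
$-I\notin\Gamma$, then $k$ is odd, and the sign of $G_k$ excludes the second
alternative.

Let $t>0$ be the distance from $x$ to $\gamma y$. Along the great circle through
these points, $F$ is a trigonometric polynomial of degree at most $k$, with norm
one and speed at least $k/\sqrt n$. Bernstein's inequality gives $|F''|\leq k^2$.
Therefore
\[
|F(x)-F(\gamma y)|\geq\frac{kt}{\sqrt n}-\frac{k^2t^2}{2}>0
\]
for large $k$, a contradiction. An injective immersion of a closed manifold is an
embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
Integrating \eqref{eq:diag} gives $m_k\sim d_k/|\bar\Gamma|$. By
Section~\ref{sec:gram}, the moduli space is $\mathcal S_k$. It is compact,
because integrating the trace of $\tau(H)=\tau(I)$ gives $\tr H=d_k$.

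In ambient coordinates, the entries of $\tau(H)$ are polynomials of degree at
most $2k+2$ on $S^n$. So $\tau(H)=\tau(I)$ imposes $\ell=O(k^n)$ independent
linear conditions. Since $\mathcal S_k$ contains a positive definite point, it
has interior in the affine space defined by these conditions. Its dimension is
therefore $\frac12m_k(m_k+1)-\ell$.

For the last assertion we use the standard rank bound for extreme points
\cite{Pat}. Let $H$ be an extreme point of $\mathcal S_k$, of rank $r$. If
$r(r+1)/2>\ell$, there is a nonzero real symmetric $H'$ supported on the range of
$H$ with $\tau(H')=0$. Then $H\pm\epsilon H'\in\mathcal S_k$ for small
$\epsilon$, which is impossible. Hence $r=O(k^{n/2})$, and $H$ defines an
immersion into $S^{r-1}$.
\end{proof}

\end{document}
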